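\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\nrk}{nrk}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}

\title{Perfect groups of arbitrary normal rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wiegold asked in 1976 whether every finitely generated perfect group is the normal closure of one element. Chen and Lodha recently found examples that need at least two. We prove that there is no bound at all: an explicit perfect group with $3k$ generators and $3k$ relations needs at least $k/16$ normal generators. Moreover, every positive integer is the normal rank of a perfect torsion-free hyperbolic group with property~(T). We deduce that normal rank is unbounded on the fundamental groups of hyperbolic integral homology $3$-spheres, and that the Ma--Qiu index is unbounded on knots with Alexander polynomial one. The lower bounds come from a Borsuk--Ulam theorem applied to a family of three-dimensional representations.
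\end{abstract}

\maketitle

\section{Introduction}

The \emph{normal rank}, or \emph{weight}, $\nrk(G)$ of a group $G$ is the least number of elements whose normal closure is $G$. If $d$ denotes the minimal number of generators, then
\begin{equation}\label{eq:trivial}
d(G^{\mathrm{ab}})\le \nrk(G)\le d(G).
\end{equation}
It has been very hard to improve on the first inequality. Wiegold's problem \cite[Problem 5.52]{Kou} asked whether a finitely generated perfect group can have normal rank greater than one. A finite perfect group cannot.

\subsection*{Previous results}
Howie \cite{How} proved that a free product of three nontrivial cyclic groups has normal rank at least $2$. Klyachko \cite{Kly} proved that $\nrk(A*\Z)\ge2$ for torsion-free $A\ne1$, and a recent preprint \cite{OAI} proves this for all $A\neq 1$. Chen and Lodha \cite{CL} solved Wiegold's problem by showing that $\nrk(A*B)\ge 2$ for nontrivial left-orderable groups $A$ and $B$. All these bounds stop at $2$. To our knowledge, no finitely generated perfect group was known to have normal rank at least $3$.

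Two routes to larger values have been proposed. Chen and Lodha ask whether a free product of $n$ nontrivial left-orderable groups has normal rank at least $n$. Osin and Thom \cite{OT} conjectured that $\nrk(G)\ge\beta_1^{(2)}(G)+1$ for torsion-free $G$. Either statement would give finitely generated perfect groups of arbitrarily large normal rank. Fisher and Lodha \cite{FL} disproved the Osin--Thom conjecture using infinitely generated groups, and left the finitely generated case open.

\subsection*{New results}
We prove unconditionally that such perfect groups exist. Write $[g,h]=ghg^{-1}h^{-1}$. For $k\ge1$ let $P_k$ be the group with the $3k$ generators $x_{i,a}$, where $1\le i\le k$ and $a\in\Z/3$, and the $3k$ relations
\begin{equation}\label{eq:rel}
x_{i,a}=\prod_{j=1}^{k}\ \prod_{b=0}^{2}\ \bigl[\,[x_{i,a},x_{j,b}]\,,\,[x_{j,b+1},x_{j,b+2}]\,\bigr].
\end{equation}
Each generator is a product of commutators, so $P_k$ is perfect.

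\begin{main}\label{A}
For every $k\ge 1$,
\[
k/16\le \nrk(P_k)\le k .
\]
In fact, if $16m<k$, then any $m$ elements of $P_k$ lie in a common proper normal subgroup of finite index.

Consequently, for every finitely generated abelian group $A$ and every integer $n\ge d(A)$, there is a finitely presented group with abelianization $A$ and normal rank exactly $n$.
\end{main}

So the abelianization puts no constraint on the normal rank beyond \eqref{eq:trivial}. The largest normal rank of a $d$-generated perfect group grows linearly in $d$, which is the fastest rate that \eqref{eq:trivial} allows. For $k\ge17$ the group $P_k$ is the union of its proper normal subgroups of finite index. Chiodo \cite{Chi} called such groups \emph{finitely annihilated} and proposed them as an approach to Wiegold's problem.

\begin{main}\label{B}
For every $n\ge1$ there is a perfect, torsion-free, word-hyperbolic group with Kazhdan's property \textup{(T)} whose normal rank is exactly $n$.
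\end{main}

A Kazhdan group has $\beta^{(2)}_1=0$ \cite{BV} and does not map onto a nontrivial free product. Theorem~\ref{B} is therefore out of reach of both routes above. We do not decide the question of Chen and Lodha or the finitely generated Osin--Thom conjecture.

The \emph{Ma--Qiu index} of a knot with group $\pi$ is the least number of elements whose normal closure in $\pi$ is $[\pi,\pi]$. It is a lower bound for the unknotting number \cite{MQ}. Its standard lower bound is the number of generators of the Alexander module.

\begin{main}\label{C}
Let $n\ge 1$.
\begin{enumerate}
\item There is a closed hyperbolic integral homology $3$-sphere $M$ with $\nrk(\pi_1M)\ge n$.
\item There is a ribbon knot in $S^3$ with trivial Alexander module and Ma--Qiu index at least $n$.
\end{enumerate}
\end{main}

The case $n=2$ of (1) is due to Chen and Lodha \cite{CL}. The manifold in (1) is not a Dehn surgery on a link in $S^3$ with fewer than $n$ components. Daemi, Liu and Miller Eismeier \cite{DLM} recently used instanton Floer theory to show that homology spheres have unbounded surgery number. Part (1) shows that the fundamental group alone already forces this.

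\subsection*{Method}
The relations \eqref{eq:rel} are designed so that $P_k$ has a highly connected family of nontrivial representations into $\PGL_3(\C)$. The family is invariant under conjugation by a subgroup $(\Z/3)^2$ that fixes no nonzero vector of $\mathfrak{sl}_3$. A Borsuk--Ulam theorem then forces any $m$ given elements to die together in some member of the family. The use of the topology of Lie groups to show that a quotient is nontrivial goes back to Gerstenhaber and Rothaus \cite{GR}, and Howie \cite{How} used an equivariant degree argument for this purpose.

Theorem~\ref{A} is proved in Sections~\ref{sec:family} and~\ref{sec:BU}, using only standard algebraic topology. For Theorem~\ref{B} we run the same argument in large positive characteristic, using \'etale cohomology.

\section{A family of representations}\label{sec:family}

Let $F$ be an algebraically closed field of characteristic different from $2$ and $3$, and let $\omega\in F$ be a primitive cube root of unity. Index the rows and columns of $3\times3$ matrices by $\Z/3$, and let $E_{ab}$ be the matrix units. For $a\ne b$ put $e_{ab}(t)=I+tE_{ab}$. For distinct $a,b,c$ we have the Steinberg relations
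\begin{gather*}
e_{ab}(s)e_{ab}(t)=e_{ab}(s+t),\\
[e_{ab}(s),e_{bc}(t)]=e_{ac}(st),\qquad [e_{ab}(s),e_{ca}(t)]=e_{cb}(-st).
\end{gather*}
Put $u_a(t)=e_{a,a+1}(t)$.

\begin{lemma}\label{lem:comm}
For $a,b\in\Z/3$ and $s,t\in F$,
\[
\bigl[\,[u_a(s),u_b(t)]\,,\,[u_{b+1}(t),u_{b+2}(t)]\,\bigr]=
\begin{cases} I&\text{if } b=a,\\ u_a(st^3)&\text{if } b\ne a.\end{cases}
\]
\end{lemma}

\begin{proof}
By cyclic symmetry we may take $a=0$. If $b=0$, the first inner commutator is trivial. If $b=1$, the left side is $[e_{02}(st),e_{21}(t^2)]=e_{01}(st^3)$. If $b=2$, it is $[e_{21}(-st),e_{02}(t^2)]=e_{01}(st^3)$.
\end{proof}

Define automorphisms $\sigma,\delta$ of the algebra $M_3(F)$ by
\[
\sigma(E_{ab})=E_{a+1,b+1},\qquad \delta(E_{ab})=\omega^{\,b-a}E_{ab}.
\]
The first is conjugation by a cyclic permutation matrix $S$, and the second is conjugation by $\operatorname{diag}(1,\omega^{-1},\omega^{-2})$. They commute and generate a group $V\cong(\Z/3)^2$. A matrix fixed by $\delta$ is diagonal, and a diagonal matrix fixed by $\sigma$ is scalar. Hence
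\begin{equation}\label{eq:nofix}
\mathfrak{sl}_3(F)^V=0 .
\end{equation}

Let $Y=FE_{01}\cup FE_{12}\cup FE_{20}$, a union of three lines in $M_3(F)$. Define $\lambda\colon Y\to F$ by $\lambda(tE_{r,r+1})=2t^3$. The group $V$ preserves $Y$ and $\lambda$, and it acts simply transitively on $\lambda^{-1}(c)$ for every $c\neq0$. Our parameter space is
\[
X_k(F)=\bigl\{N=(N_1,\dots,N_k)\in Y^k:\ \lambda(N_1)+\dots+\lambda(N_k)=1\bigr\}.
\]
Every $N\in X_k(F)$ has a nonzero coordinate, so the diagonal action of $V$ on $X_k(F)$ is free.

\begin{prop}\label{prop:family}
For each $N\in X_k(F)$ there is a homomorphism $\rho_N\colon P_k\to\SL_3(F)$ with
\[
\rho_N(x_{i,a})=I+\sigma^a(N_i).
\]
These homomorphisms have the following properties.
\begin{enumerate}
\item For fixed $g\in P_k$, the entries of $\rho_N(g)$ are polynomials in the entries of $N$.
\item $\rho_{vN}(g)=v(\rho_N(g))$ for all $v\in V$ and $g\in P_k$.
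\item The induced homomorphism $\bar\rho_N\colon P_k\to\PGL_3(F)$ is nontrivial.
\end{enumerate}
\end{prop}

\begin{proof}
Write $N_i=t_iE_{r_i,r_i+1}$, so that the proposed image of $x_{i,a}$ is $u_{a+r_i}(t_i)$. Fix $i,a,j$. As $b$ runs through $\Z/3$, so does $b+r_j$. By Lemma~\ref{lem:comm}, one of the three corresponding factors in \eqref{eq:rel} is sent to $I$, and the other two are sent to $u_{a+r_i}(t_it_j^3)$. The right side of \eqref{eq:rel} is therefore sent to
\[
u_{a+r_i}\Bigl(t_i\sum_{j=1}^k 2t_j^3\Bigr)=u_{a+r_i}(t_i).
\]
So $\rho_N$ is well defined.

Property (1) holds because $\rho_N(x_{i,a}^{\pm1})=I\pm\sigma^a(N_i)$. Both sides of (2) are homomorphisms in $g$, and they agree on generators because $V$ is abelian. For (3), some $N_i$ is nonzero, and then $I+N_i$ is not scalar.
\end{proof}

\section{The lower bound}\label{sec:BU}

We treat two settings at once.
\begin{itemize}
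\item[(top)] $F=\C$, the space $Z$ is a compact polyhedron, maps are continuous, and cohomology is singular cohomology.
\item[(alg)] $Z$ is an affine variety over $F$, possibly reducible, maps are regular, and cohomology is \'etale cohomology.
\end{itemize}
Only (top) is used for Theorems~\ref{A} and~\ref{C}. Let $\mu_q\subset F$ denote the group of $q$th roots of unity, and identify $\mu_3$ with $\F_3$ by means of $\omega$.

In the setting (top), the next lemma is the well-known Borsuk--Ulam theorem for elementary abelian groups; see \cite{Oz,Vol}. We give a proof that works in both settings.

\begin{lemma}\label{lem:BU}
Let $r\ge 1$ and let $V$ act freely on $Z$. Assume that $Z$ is nonempty and connected, and that $H^j(Z;\F_3)=0$ for $0<j<2r$. Let $\chi_1,\dots,\chi_r\colon V\to\mu_3$ be nontrivial characters, and let $f_1,\dots,f_r\colon Z\to F$ satisfy $f_l(vz)=\chi_l(v)f_l(z)$. Then $f_1,\dots,f_r$ have a common zero.
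\end{lemma}

\begin{proof}
The quotient map $Z\to B=Z/V$ is a Galois covering with group $V$, finite \'etale in case (alg). It defines a ring homomorphism
\[
\kappa\colon H^*(V;\F_3)\to H^*(B;\F_3),
\]
which commutes with the Bockstein $\beta$ of the sequence $1\to\mu_3\to\mu_9\to\mu_3\to1$. The map $\kappa$ is the edge map of the spectral sequence of the covering,
\[
E_2^{i,j}=H^i\bigl(V;H^j(Z;\F_3)\bigr)\ \Longrightarrow\ H^{i+j}(B;\F_3);
\]
for (alg) see \cite[III.2.20]{Milne}. The differentials ending at position $(2r,0)$ start in rows $1,\dots,2r-1$, which vanish. So $\kappa$ is injective in degree $2r$.

View $\chi_l$ as a nonzero element of $H^1(V;\F_3)$. The Bocksteins of a basis of $H^1(V;\F_3)$ generate a polynomial subring of $H^*(V;\F_3)$, and each $\beta\chi_l$ is a nonzero linear form in this subring. Their product is thus nonzero. Putting $c_l=\kappa(\beta\chi_l)$, we get
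\begin{equation}\label{eq:euler}
c_1c_2\cdots c_r\ne0\quad\text{in } H^{2r}(B;\F_3).
\end{equation}

The function $f_l^3$ is $V$-invariant, so it descends to a function $h_l$ on $B$. Let $B_l\subset B$ be the open set where $h_l\ne0$. Over $B_l$, the function $f_l$ defines a $\chi_l$-equivariant map from $Z$ to the $\mu_3$-covering of cube roots of $h_l$. Hence this covering has class $\kappa(\chi_l)|_{B_l}$. It is induced from the $\mu_9$-covering of ninth roots of $h_l$. So its class lifts to $H^1(B_l;\mu_9)$ and has zero Bockstein.

Thus $c_l|_{B_l}=0$, and $c_l$ comes from $H^2(B,B_l;\F_3)$, the cohomology with support in $B\setminus B_l$. The product $c_1\cdots c_r$ therefore comes from $H^{2r}(B,B_1\cup\dots\cup B_r;\F_3)$. If the $f_l$ had no common zero, the sets $B_l$ would cover $B$ and this group would vanish, contradicting \eqref{eq:euler}.
\end{proof}

\begin{prop}\label{prop:kill}
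Let $m\ge1$. In either setting, let $Z\subset X_k(F)$ be nonempty, connected and $V$-invariant, with $H^j(Z;\F_3)=0$ for $0<j<16m$. Then for any $g_1,\dots,g_m\in P_k$ there is $N\in Z$ such that
\[
\bar\rho_N(g_1)=\dots=\bar\rho_N(g_m)=1.
\]
\end{prop}

\begin{proof}
By Proposition~\ref{prop:family}, the map
\[
\Phi\colon Z\to\mathfrak{sl}_3(F)^m,\qquad \Phi(N)=\Bigl(\rho_N(g_l)-\tfrac13\tr\bigl(\rho_N(g_l)\bigr)I\Bigr)_{l=1}^m
\]
is polynomial and $V$-equivariant. The target has dimension $8m$ and has a basis of eigenvectors for $V$. By \eqref{eq:nofix}, none of the corresponding characters is trivial. Apply Lemma~\ref{lem:BU} with $r=8m$ to the coordinates of $\Phi$ in this basis. We obtain $N$ with $\Phi(N)=0$, which says that every $\rho_N(g_l)$ is scalar.
\end{proof}

Let $J_k\subset X_k(\C)$ be the set of those $N$ for which all $\lambda(N_i)$ are real and nonnegative. If $\lambda(N_i)=\lambda_i>0$, then $N_i=(\lambda_i/2)^{1/3}\,v_i(E_{01})$ for a unique $v_i\in V$. If $\lambda(N_i)=0$, then $N_i=0$. So $J_k$ is the join of $k$ copies of the nine-point set $V$, with join coordinates $\lambda_1,\dots,\lambda_k$. It is therefore homotopy equivalent to a wedge of $(k-1)$-spheres. It is also $V$-invariant. Hence
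\begin{equation}\label{eq:join}
\text{Proposition~\ref{prop:kill} applies to $Z=J_k$ whenever $0<16m<k$.}
\end{equation}

To obtain exact values of the normal rank we use the following observation.

\begin{lemma}\label{lem:exact}
If $G$ is finitely presented and $0\le n\le\nrk(G)$, then $G$ has a finitely presented quotient of normal rank exactly $n$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_s$ normally generate $G$, with $s=\nrk(G)$. The group $G/\ncl{g_{n+1},\dots,g_s}$ is normally generated by $n$ elements. If fewer sufficed, then fewer than $s$ would suffice for $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $16m<k$ and $g_1,\dots,g_m\in P_k$. By \eqref{eq:join}, some $\bar\rho_N\colon P_k\to\PGL_3(\C)$ kills all the $g_l$. (For $m=0$ take any $N\in J_k$.) Since $\bar\rho_N$ is nontrivial, the $g_l$ do not normally generate $P_k$. Thus $\nrk(P_k)\ge k/16$.

The image of $\bar\rho_N$ is a nontrivial finitely generated linear group, so by Malcev's theorem it has a nontrivial finite quotient. The kernel of the map from $P_k$ to that quotient is a proper normal subgroup of finite index containing all the $g_l$.

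Killing $x_{1,0},\dots,x_{k,0}$ kills every factor on the right of \eqref{eq:rel}, and hence every generator. Thus $\nrk(P_k)\le k$.

Finally, let $A$ be an abelian group generated by $a_1,\dots,a_n$. By Lemma~\ref{lem:exact} there is a finitely presented perfect group $P$ of normal rank $n$. Let $p_1,\dots,p_n$ normally generate it. The group $P\times A$ has abelianization $A$ and normal rank at least $n$. In its quotient by the normal closure of the elements $(p_l,a_l)$, each $p_l$ is central. The image of $P$ is then central and perfect, so it is trivial, and the $a_l$ die as well. Hence $\nrk(P\times A)=n$.
\end{proof}

\section{Kazhdan groups and hyperbolic groups}

For a prime $p\ge5$, let $Q_{k,p}$ be the quotient of $P_k$ by the relations
\begin{equation}\label{eq:KMS}
x^p=1,\qquad [[x,y],x]=[[x,y],y]=1,
\end{equation}
where $x$ and $y$ range over the $3k$ generators. It is finitely presented and perfect. Relations of this type define the Kac--Moody--Steinberg groups of Ershov and Jaikin-Zapirain. The next lemma is an instance of their criterion \cite[Theorem 1.2]{EJ}, which builds on \cite{DJ}. We include the short proof.

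\begin{lemma}\label{lem:T}
If $p>(3k-1)^2$, then $Q_{k,p}$ has property \textup{(T)}.
\end{lemma}

\begin{proof}
Fix a unitary representation and put $\varepsilon=p^{-1/2}$. For each generator $x$, let $q_x=1-\frac1p\sum_{l=0}^{p-1}x^l$. This is the projection onto the orthogonal complement of the $x$-fixed vectors.

We claim that for any two generators $x,y$, the spectrum of $q_x+q_y$ lies in $\{0\}\cup[1-\varepsilon,2]$. The group $\langle x,y\rangle$ is a quotient of the Heisenberg group of order $p^3$, so it suffices to check the irreducible representations of that group. In dimension one the eigenvalue is $0$, $1$ or $2$. In dimension $p$, the fixed spaces of $x$ and $y$ are lines, spanned by unit vectors with inner product $\varepsilon$. On the span of these lines $q_x+q_y$ has eigenvalues $1\pm\varepsilon$, and on its orthogonal complement it equals $2$. This proves the claim.

It follows that
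\[
q_xq_y+q_yq_x=(q_x+q_y)^2-(q_x+q_y)\ge-\varepsilon(q_x+q_y).
\]
Put $\Delta=\sum_xq_x$. Summing over unordered pairs of generators gives
\[
\Delta^2\ge\bigl(1-(3k-1)\varepsilon\bigr)\Delta,
\]
and the constant is positive. If the representation almost has invariant vectors, then $0$ lies in the spectrum of $\Delta$. By the inequality it is isolated there, so it is an eigenvalue. Any vector in $\ker\Delta$ is invariant.
\end{proof}

\begin{lemma}\label{lem:etale}
Let $k\ge2$. For all sufficiently large primes $p$, the variety $X_k(\overline{\F}_p)$ is nonempty and connected, and its \'etale cohomology with coefficients in $\F_3$ vanishes in degrees $0<j<k-1$.
\end{lemma}

\begin{proof}
We first show that $X_k(\C)$ deformation retracts onto $J_k$, following Pham's argument for Fermat hypersurfaces \cite[\S9]{Milnor}. Under $\lambda^{\times k}\colon Y^k\to\C^k$, the space $X_k(\C)$ is the preimage of the hyperplane $\sum\lambda_i=1$, and $J_k$ is the preimage of the standard simplex. Retract the hyperplane onto the simplex by two straight-line homotopies. The first moves each point to its real part. The second moves a real point $(\lambda_i)$ to $(\lambda_i^+/\sum_j\lambda_j^+)$, where $\lambda_i^+=\max(\lambda_i,0)$.

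In each homotopy, a coordinate that starts at zero stays zero, and any other coordinate can vanish only at the final time. The map $\lambda\colon Y\setminus\{0\}\to\C\setminus\{0\}$ is a covering, and $\lambda^{-1}(0)=\{0\}$. So each homotopy lifts uniquely, coordinate by coordinate. Where a coordinate is nonzero, its lift is continuous by the homotopy lifting property. Where it is zero, the lift is continuous because $\|N_i\|=|\lambda(N_i)/2|^{1/3}$. Thus $X_k(\C)\simeq J_k$, a wedge of $(k-1)$-spheres.

Now write $N_i=\sum_az_{i,a}E_{a,a+1}$. Then $X_k$ is defined by the equations
\[
z_{i,a}z_{i,b}=0\quad(a\ne b),\qquad 2\sum_{i,a}z_{i,a}^3=1 .
\]
They define a scheme $f\colon\mathcal X\to\operatorname{Spec}\Z[1/6]$ of finite type. Deligne's generic base change theorem \cite[Th\'eor\`eme 1.9]{Del} says that, over a dense open subset of the base, the sheaves $R^jf_*\F_3$ are constructible and their formation commutes with arbitrary base change. After shrinking the open set, those with $j<k$ are locally constant. Hence, for all but finitely many $p$ and all $j<k$,
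\[
H^j_{\text{\'et}}(\mathcal X_{\overline{\F}_p};\F_3)\cong H^j_{\text{\'et}}(\mathcal X_{\C};\F_3)\cong H^j(X_k(\C);\F_3).
\]
The second isomorphism is Artin's comparison theorem. The lemma follows, with the case $j=0$ giving that the variety is nonempty and connected.
\end{proof}

\begin{prop}\label{prop:T}
For every $n\ge1$ there is a finitely presented perfect group with property \textup{(T)} and normal rank exactly $n$.
\end{prop}

\begin{proof}
Put $k=16n+1$. Choose $p$ large enough for Lemmas~\ref{lem:T} and~\ref{lem:etale}, and let $F=\overline{\F}_p$. In $\SL_3(F)$ we have $u_a(s)^p=I$. Any two matrices $u_a(s),u_b(t)$ lie in a common conjugate of the upper unitriangular group, which is nilpotent of class two. So every $\rho_N$ with $N\in X_k(F)$ respects \eqref{eq:KMS} and factors through $Q_{k,p}$.

By Lemma~\ref{lem:etale}, Proposition~\ref{prop:kill} applies in the setting (alg) with $Z=X_k(F)$ and $m=n$. So any $n$ elements of $Q_{k,p}$ are killed by a nontrivial homomorphism, and $\nrk(Q_{k,p})>n$. Perfectness and property (T) pass to quotients, so Lemma~\ref{lem:exact} finishes the proof.
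\end{proof}

To pass to hyperbolic groups we use two published results.
\begin{itemize}
\item[(R)] \cite[Corollary 1.2]{BO}. Let $H$ be a non-elementary torsion-free hyperbolic group and $Q$ a finitely presented group. There is an exact sequence $1\to K\to G\to Q\to1$ in which $G$ is torsion-free hyperbolic and $K$ is a quotient of $H$.
\item[(O)] \cite[Theorem 2.4]{Osin}, as stated in \cite[Theorem 2.1]{BO}. Let $G$ be a torsion-free hyperbolic group, $U\le G$ a non-cyclic subgroup, and $t_1,\dots,t_r\in G$. There are $w_1,\dots,w_r\in U$ such that $G/\ncl{t_1w_1,\dots,t_rw_r}$ is non-elementary, torsion-free and hyperbolic.
\end{itemize}
The cited form of (O) concerns \emph{suitable} subgroups. In a torsion-free hyperbolic group these are exactly the non-cyclic ones. Recall also that in a non-elementary torsion-free hyperbolic group, nontrivial elements have cyclic centralizers and nontrivial normal subgroups are non-cyclic.

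\begin{proof}[Proof of Theorem~\ref{B}]
Let $L$ be a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. It is non-elementary hyperbolic and has property (T). Apply (O) with $U=[L,L]$ and with $t_1,\dots,t_r$ generating $L$. The quotient $H$ is a perfect, non-elementary, torsion-free hyperbolic group with property (T).

Let $Q$ be given by Proposition~\ref{prop:T}, and apply (R) to $H$ and $Q$. Perfectness and property (T) are preserved by extensions, so $G$ has both. Being nontrivial, perfect and torsion-free, $G$ is non-elementary. Lift $n$ normal generators of $Q$ to $G$, and let $R$ be the normal closure of the lifts. Then $G=RK$.

If $K=1$ we are done. Otherwise $R$ and $K$ are both non-cyclic, so they do not centralize each other. Hence $R\cap K\supset[R,K]$ is a nontrivial normal subgroup, and so is non-cyclic. Apply (O) with $U=R\cap K$ and with $t_1,\dots,t_r$ generating $K$. The quotient $G_1$ is perfect, torsion-free, hyperbolic and has property (T). The new relators lie in $K$, so $G_1$ maps onto $Q$ and $\nrk(G_1)\ge n$. In $G_1$ the image of $K$ lies in the image of $R$, so $\nrk(G_1)\le n$.
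\end{proof}

\section{Homology spheres and knots}

In this section $k=16n$.

\begin{proof}[Proof of Theorem~\ref{C}(1)]
Let $W_0$ be the boundary connected sum of $3k$ copies of $S^1\times B^3$. Identify $\pi_1(\partial W_0)=\pi_1(W_0)$ with the free group on the $x_{i,a}$, and represent the relators \eqref{eq:rel} by a link in $\partial W_0$. By Myers' theorem \cite[Theorem 1.1]{Myers} and Thurston's hyperbolization theorem, every link in a closed orientable $3$-manifold is homotopic to one with hyperbolic complement of finite volume. Choose the link in this way.

Attach $2$-handles along the link, with any framings, to obtain a $4$-manifold $W$. Put $M=\partial W$. Then $W$ is homotopy equivalent to the presentation complex of $P_k$. The exponent-sum matrix of the presentation is the identity, so $W$ is acyclic. By Lefschetz duality, $M$ is an integral homology sphere.

Turned upside down, $W$ is built from $M$ by attaching handles of index at least $2$. So $\pi_1M$ maps onto $\pi_1W=P_k$, and $\nrk(\pi_1M)\ge n$ by Theorem~\ref{A}. By Thurston's hyperbolic Dehn surgery theorem, $M$ is hyperbolic when all the framings are sufficiently large.
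\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}(2)]
Consider the group of all maps $J_k\to\PGL_3(\C)$. Let $\bar P$ be the image of $P_k$ in it under $g\mapsto(N\mapsto\bar\rho_N(g))$. The constant map with value the permutation matrix $S$ conjugates the image of $x_{i,a}$ to the image of $x_{i,a+1}$. So $G=\bar P\langle S\rangle$ is a finitely generated group in which $\bar P$ is normal. Since $\bar P$ is perfect and $G/\bar P$ is cyclic, $G'=G''=\bar P$.

Killing $S$ identifies $x_{j,b+1}$ with $x_{j,b+2}$, and then \eqref{eq:rel} kills every generator. So $G$ is generated by $S$ and finitely many conjugates $h_lSh_l^{-1}$, where $1\le l\le r$ and $h_l\in\bar P$. Map the free group on $y_0,\dots,y_r$ onto $G$ by $y_0\mapsto S$ and $y_l\mapsto h_lSh_l^{-1}$. As $h_l\in G''$, it has a preimage $w_l$ in the second derived subgroup of this free group. Then $G$ is a quotient of
\[
\Gamma=\langle y_0,\dots,y_r\mid y_l=w_ly_0w_l^{-1}\ \ (1\le l\le r)\rangle .
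\]

Take an unlink with meridians $y_0,\dots,y_r$. For each $l\ge1$, join component $l$ to component $0$ by an orientation-compatible band that reads the word $w_l$. The result is a ribbon knot $\mathcal K$. The exterior $E\subset B^4$ of its ribbon disc is built from one $0$-handle, $r+1$ one-handles and $r$ two-handles, according to the presentation of $\Gamma$ \cite[\S6.2]{GS}. Its boundary is the $0$-surgery on $\mathcal K$. Writing $\pi$ for the knot group, we have surjections
\[
\pi\to\pi_1(\partial E)\to\Gamma\to G .
\]

Let $\Lambda=\Z[t^{\pm1}]$, with every $y_l$ acting as $t$. Abelianized Fox derivatives depend only on the class of a word modulo the second derived subgroup. So the chain complex of $E$ over $\Lambda$ is that of the presentation $\langle y_0,\dots,y_r\mid y_l=y_0\rangle$, whose complex is homotopy equivalent to a circle. Thus $H_1(E;\Lambda)=0$ and $H^2(E;\Lambda)=0$. By duality $H_2(E,\partial E;\Lambda)=0$. The exact sequence of the pair gives $H_1(\partial E;\Lambda)=0$, and this is the Alexander module of $\mathcal K$.

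Suppose that $[\pi,\pi]$ is the normal closure in $\pi$ of $m<n$ elements. Then $\bar P=G'$ is the normal closure in $G$ of their images. Since $16m<k$, by \eqref{eq:join} these images all take the value $1$ at some point $N\in J_k$. Evaluation at $N$ is a homomorphism defined on all of $G$, so it kills $\bar P$. This contradicts Proposition~\ref{prop:family}(3).
\end{proof}

\end{document}
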